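\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bk}{\boldsymbol{k}}
\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\bq}{\boldsymbol{q}}
\newcommand{\bg}{\boldsymbol{g}}
\newcommand{\ph}{\mathrm{ph}}

\begin{document}

\title{The Phonon Spectrum of Dense Hard-Core Bose Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
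\maketitle

\begin{abstract}
We consider bosons in two or three dimensions with a translation-invariant hard-core pair potential of finite range whose classical ground state is a locally stable lattice. For small but fixed $\hbar$, and in the thermodynamic limit at a fixed density, we determine the low-lying eigenvalues in every sector of total momentum. They are those of free acoustic phonons, together with a rigid motion that carries a reciprocal lattice vector. The examples include purely repulsive potentials with arbitrarily weak anisotropy.
\end{abstract}

\tableofcontents

\section{Introduction}
Much is now known about the ground state of a dilute Bose gas in the thermodynamic limit. The Lee-Huang-Yang formula has been proved for hard spheres \cite{FS,BBCOS}, and a proof of condensation has been announced \cite{OAI}. Far less is known at high density. Lundholm, Portmann and Solovej \cite{LPS} derived from local estimates a lower bound on the energy that is valid at every density, but such a bound does not describe the state or its excitations.

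Consider the Hamiltonian
\begin{equation}\label{eq:H}
\hat H=-\frac{\hbar^2}{2}\sum_{j=1}^N\Delta_j+\sum_{j<k}W(x_j-x_k)
\end{equation}
on $L^2_{\rm sym}(\Lambda^N)$, where $\Lambda$ is a flat torus of dimension $d\in\{2,3\}$. The low-temperature physics of both liquids and solids rests on the postulate that the low-lying excitations of \eqref{eq:H} are independent sound quanta; see \cite{CDZ} for the mathematical problem in the liquid case. Apart from solvable models in one dimension \cite{Lieb}, such a description has been justified in limits where the interaction is scaled with the size of the system \cite{Sei,DN,BBCS}, and it has been studied in perturbation theory \cite{DP}. We know of no derivation for $d\ge2$ in which potential, mass and density all stay fixed as $N\to\infty$. Our aim is to give one in the solid phase.

We assume that $W$ has a hard core and that a lattice $\cL$ minimizes the classical energy in a local and non-degenerate way (Assumptions~\ref{ass:core} and \ref{ass:stab}). For small $\hbar$ we construct a nearby lattice $\cL_\hbar$ and take
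\[
\Lambda=\R^d/n\cL_\hbar,\qquad N=n^d,\qquad n\to\infty .
\]
Let $\cL_\hbar^*$ be the reciprocal lattice and $E_0$ the ground state energy. Let $E_1(\bp)\le E_2(\bp)\le\dots$ be the eigenvalues of $\hat H$ in the sector $-i\sum_j\nabla_j=\bp\in n^{-1}\cL_\hbar^*$. Given frequencies $\omega_1(\bk),\dots,\omega_d(\bk)$, the free phonon field has energy and momentum
\[
H_\ph=\sum_{\bk\in\cL^*_\hbar\setminus\{0\}}\sum_{\sigma=1}^d\omega_\sigma(\bk)\,a^*_{\bk\sigma}a_{\bk\sigma},
\qquad P_\ph=\sum_{\bk,\sigma}\bk\,a^*_{\bk\sigma}a_{\bk\sigma}.
\]
We write $\lambda_1(\bq)\le\lambda_2(\bq)\le\dots$ for the eigenvalues of $H_\ph$ in the sector $P_\ph=\bq$. \textbf{Our main result}, Theorem~\ref{thm:main}, is that for suitable frequencies, positive and homogeneous of degree one,
\begin{equation}\label{eq:main}
E_j\Big(\bg+\frac{\bq}{n}\Big)=E_0+\frac{\hbar^2}{2N}\Big|\bg+\frac{\bq}{n}\Big|^2+\frac{\hbar}{n}\big(\lambda_j(\bq)+o(1)\big)
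\end{equation}
for every $j$ and $\bq\in\cL_\hbar^*$, uniformly in $\bg\in\cL_\hbar^*$. The remaining sectors contain no excitations of order $1/n$. There are thus $d$ acoustic branches, and the gap at zero momentum is of order $1/n$. The states labelled by $\bg$ form the tower that Anderson \cite{And} associated with a broken continuous symmetry.

No lattice is built into \eqref{eq:H}. Particles may be exchanged, and vacancies, voids and dislocations of all sizes occur in the path integral. Crystallization for classical energy minimizers is reviewed in \cite{BL}; see also \cite{Theil}. The closest result with fluctuations that we know is that of Giuliani and Theil \cite{GT}, who prove positional order for a classical harmonic lattice model with dislocations.

The proof has three parts. In Section~\ref{sec:geo} we write the path integral exactly as a sum over graphs that look like $\Z^{d+1}$ away from their defects. In Section~\ref{sec:gen} we remove isolated defects and anharmonic terms scale by scale, each by an integration over a box, until a Gaussian remains. The spectrum is then read off from traces with twisted boundary conditions in time. Examples are given in Section~\ref{sec:app}, and the estimates on Gaussian fields are collected in the Appendix.

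Renormalization by conditional expectations and harmonic extensions is due to Shen \cite{Shen}, and the extraction of quadratic terms follows \cite{BY}. Sorting defects by their degree of isolation goes back to \cite{FrS}; for the doubling argument that we use, see \cite{DRS}. Our local stability condition is a continuum version of the $m$-potentials of \cite{HS}.

The result has two limitations. The parameter $\hbar$ must be small, and non-degeneracy requires that $W$ fix the orientation of the lattice. The potential may be arbitrarily close to a radial one, but radial potentials, in particular pure hard spheres, are not covered.

\section{Basic Geometric Estimates}\label{sec:geo}
\subsection{Assumptions and Conventions}
\begin{assumption}[Hard Core]\label{ass:core}
The potential $W$ is even and equals $+\infty$ for $|x|<a$. For $|x|\ge a$ it is bounded and measurable, with bounded support. Distinct points of $\cL=\Z e_1+\dots+\Z e_d$ are more than $a$ apart, and the open balls of radius $a$ around them cover $\R^d$.
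\end{assumption}

A configuration will mean a set of points with mutual distances at least $a$.

\begin{assumption}[Local Stability]\label{ass:stab}
There are $P,\mu\in\R$, $c_0>0$, a radius $R>\max_i|e_i|$ that is not the length of a lattice vector, and bounded measurable functions $h,g\ge0$ of the part of a configuration in $\{|x|<R\}$, such that on every large flat torus
\begin{equation}\label{eq:stab}
\sum_{\{x,x'\}\subset X}W(x-x')-\mu|X|+P|\Lambda|=\sum_{x\in X}h(X-x)+\int_\Lambda g(X-y)\,dy .
\end{equation}
The function $g$ vanishes on all configurations that are sufficiently close in $\{|x|<2R\}$ to a translate of $\cL$. The function $h$ is $C^3$ in the positions near $\cL$, with $h(\cL)=0$, and
\begin{equation}\label{eq:coerc}
h(X)\ge c_0\sum_{e\in\{\pm e_1,\dots,\pm e_d\}}\min\{\dist(e,X)^2,1\}\qquad\text{if }0\in X .
\end{equation}
\end{assumption}

By symmetrizing we may assume that $h$ and $g$ are invariant under $X\mapsto-X$. Put $D=d+1$. We use coordinates in the basis $(e_i)$. Distances in space-time refer to the maximum norm $|\cdot|_\infty$ of these coordinates and time, while $|\cdot|$ remains the physical norm. Let $B_r=\{z\in\Z^D:|z|_\infty\le r\}$.

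We choose, in this order, a large integer $\ell_0$, a large integer $k_0$, a small $\delta>0$ and a small $\hbar$. Unless indicated, $C$ and $c$ depend only on the data above and on $\ell_0$. Set
\begin{gather*}
M_k=(k+k_0)^{10},\qquad \kappa_k=(k+k_0)^{-2},\qquad \ell_{k+1}=M_k\ell_k,\qquad r_k=200\ell_k,\\
\alpha=\hbar^{1/3},\qquad \eps_k=\alpha\,\ell_k^{-D-1}.
\end{gather*}
We often use that $\sum_kM_k^C(\alpha/\ell_k)^c\to0$ as $\hbar\to0$, for any fixed $C,c>0$.

\subsection{Networks}
A \emph{network} consists of \emph{cells}, arranged in slabs indexed by integer times. A cell represents the trajectory of one particle during one unit of time. There are two kinds of links. The successor links form a bijection from each slab to the next, and for $1\le i\le d$ the $i$-\emph{bonds} form a partial injection of each slab into itself. Each cell has a mark $m(c)\in\{0,1,2,\dots\}$ and is called marked if $m(c)>0$. The flat network $\Z^D$ has all links and no marked cells.

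We use two types of networks. A \emph{patch} with core $B_r$ arises from $\Z^D$ when the cells of $B_r$ are replaced by finitely many others, which are attached to the rest only at the loose ends. A \emph{toric} network has $\tau n$ cyclically ordered slabs of $n^d$ cells, where $\tau$ is an integer and $1\le\tau\le\log n$. It lives in the space-time $\Lambda\times[0,\tau n]$, with $(x+\zeta,\tau n)$ identified with $(x,0)$. Here $\zeta\in\Lambda$ is a twist, and $\Lambda=\R^d/n\cL'$ with $\cL'=(1+O(\sqrt\hbar))\cL$.

A \emph{chart} of radius $r$ at $c$ is a link-preserving map from $B_r$ to unmarked cells with $0\mapsto c$. Let $\varrho(c)$ be the largest such radius; it is zero if there is none, and is capped at $n/10$ on a torus. A cell is \emph{good} if $\varrho(c)\ge\ell_0$ and \emph{bad} otherwise. We put
\[
\beta(G)=\sum_{c\text{ bad}}(1+m(c)).
\]

A \emph{field} assigns to each cell a path $x_c$ on $[0,1]$, continuously along successor links, with values in $\R^d$ for a patch and in $\Lambda$ otherwise. For an $i$-bond $b=(c,c')$ let $\xi_b=x_{c'}-x_c-e_i$. On the torus a lift of $\xi_b$ to $\R^d$ is part of the field, and the choice of a connected component of the space of fields is regarded as part of the network. Any two fields on a network then differ by an $\R^d$-valued function. A field is a $\lambda$-\emph{placement} if the hard core is respected at all times and
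\[
|\xi_b(t)|_\infty\le\lambda,\qquad \osc x_c\le\max\{\lambda,m(c)\}.
\]
We always have $\lambda\le3\delta$.

If the bonds in the chart of a good cell $c$ obey this bound, we interpolate the positions multilinearly at each time. The image of $[-\frac12,\frac12]^d$ is the \emph{tile} of $c$. The interpolation has gradient $1+O(\delta)$, so by Assumption~\ref{ass:core} each point within $\ell_0/2$ of $x_c$ is closer than $a$ to a particle of the chart. Placements therefore have the following properties.
\begin{itemize}
\item[(P1)] Charts are injective, tiles have disjoint interiors, and no particle from outside the chart of $c$ can enter the tile of $c$.
\item[(P2)] A connected open set of space-time at distance at least $5$ from the starting points of all bad cells is either covered by tiles or meets none, because its tiled part is open and closed. If it is covered, the inverse interpolations define a continuous \emph{phase} $\theta$ with values in $\R^d/\Z^d$. It vanishes exactly at the particles, has spatial gradient $1+O(\delta)$, and changes by $O(\delta)$ in unit time.
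\item[(P3)] Links between unmarked cells commute, by the hard core. Hence every bad cell is within $C$ links of a marked cell or a missing bond. A cell with $\varrho<r\le n/10$ starts within distance $Cr$ of a bad cell. Consequently
\begin{equation}\label{eq:vol}
\#\{c:\varrho(c)<r\}\le Cr^DN_r,
\end{equation}
where $N_r$ is the number of boxes of side $r$ needed to cover the starting points of the bad cells.
\end{itemize}

\subsection{Islands and Defects}
Let $X$ be a set of cells containing all bad ones, and join two of its elements if their graph distance is at most $10L$. A resulting component is an $(r,L)$-\emph{island} if the network around it is isomorphic to the part $B_L$ of a patch with core $B_r$, with the component inside the core. To \emph{fill} the island is to replace the core by $B_r\subset\Z^D$. Two such identifications differ by a translation, so the result does not depend on the choice. A core has graph diameter at most $Cr$, since every trajectory leaves it within $2r+1$ steps. It follows that for $r\ll L$, filling one island affects neither the other components nor the question whether they are islands. A $k$-\emph{island} is an $(r_k,2\ell_{k+1})$-island.

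\begin{lemma}[Surgery]\label{lem:surgery}
Let $G'$ arise from $G$ by filling some $(r,L)$-islands, where $\ell_0\le r\ll L$, and let $\lambda'=(1+Cr/L)\lambda$. A $\lambda$-placement of $G$ gives a $\lambda'$-placement of $G'$ that is unchanged outside the boxes $B_{L/2}$. It also gives $\lambda$-placements of the patches that are unchanged in $B_{2r}$ and equal to a translate of $\cL$ outside $B_{Cr}$. Conversely, $\lambda$-placements of $G'$ and of the patches give a $\lambda'$-placement of $G$.
\end{lemma}
\begin{proof}
On $B_L\setminus B_r$ let $y(s)$ be the displacement from the lattice, as a function of the space-time label $s\in\R^D$. We normalize it to vanish at a point of the inner boundary, so that $|y(s)|_\infty\le\lambda(|s|_1+Cr)$. If $\psi\ge0$ is $\lambda''$-Lipschitz for $|\cdot|_1$ and $\lambda''\ge\lambda$, then truncating each coordinate of $y$ to $[-\psi,\psi]$ preserves the bounds on bonds and oscillations, with constant $\lambda''$.

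For a large constant $A$, the choice $\psi=\lambda(Ar-|s|_1)_+$ leaves $B_{2r}$ unchanged and makes $y$ vanish outside $B_{Ar}$. This places the patch. The choice $\psi=\lambda'(|s|_1-5Ar)_+$ changes nothing outside $B_{L/2}$ and makes $y$ vanish on a neighborhood of $B_{Ar}$. After this second truncation we may put either the lattice or the truncated patch into $B_{Ar}$. The hard core is respected because, by (P1), a shell of tiles separates the particles inside it from those outside, and because the interpolation still has gradient $1+O(\delta)$.
\end{proof}

\begin{lemma}\label{lem:partner}
Let $G$ be toric, with $n\ge\ell_{j+2}$ and a given placement, and let $X$ contain all bad cells. Attach to the starting point of each $c\in X$ a spatial segment of length $m(c)$, and let $Y$ be the union of these points and segments. If $X$ has no $j$-island, then for each $y\in Y$ there is $y'\in Y$ with $100\ell_j<|y-y'|_\infty\le40\ell_{j+1}$.
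\end{lemma}
\begin{proof}
Suppose not, and let $U$ be the shell around $y$ with radii $110\ell_j$ and $39\ell_{j+1}$. The cells that start inside its inner boundary have marks at most $200\ell_j$. Following a trajectory from there, we thus find a good cell that starts in $U$. By (P2), $U$ is tiled. It is simply connected since $D\ge3$, so the phase lifts to $\R^d$. The lift is injective in each time slice, as its gradient is $1+O(\delta)$. It therefore provides a copy of $B_{30\ell_{j+1}}\setminus B_{r_j}$ in $G$. By (P1) this copy separates the enclosed cells from the others, and the enclosed part of $X$ is a $j$-island.
\end{proof}

For the physical torus, define $k_*$ by $\ell_{k_*+1}\le n<\ell_{k_*+2}$. We \emph{reduce} a network by filling all $(2r_k,\ell_{k+1})$-islands of its set of bad cells, successively for $k=0,\dots,k_*-1$. The patches that are removed, together with the final toric network, are the \emph{defects} of $G$. A patch is reduced in the same way until $\Z^D$ is reached. A network is \emph{admissible} if each of its defects has a $2\delta$-placement. For a defect $\gamma$, let $\hat\gamma$ be the set of its cells with $\varrho<6\ell_0$. These cells are untouched by the earlier fillings and so belong to $G$.

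\begin{lemma}\label{lem:adm}
\begin{itemize}
\item[(a)] A network with a $\delta$-placement $x$ is admissible, and each defect $\gamma$ has a $2\delta$-placement equal to $x$ on $\hat\gamma$.
\item[(b)] An admissible network has a $3\delta$-placement.
\item[(c)] Let $k<k_*$. Suppose that $G$ contains the part $B_{2\ell_{k+1}}$ of a patch with core $B_{3r_k/2}$, and that all bad cells outside the core are at graph distance more than $15\ell_{k+1}$ from it. Then the defects of $G$ are those of the patch together with those of the filled network.
\end{itemize}
\end{lemma}
\begin{proof}
Parts (a) and (b) follow from Lemma~\ref{lem:surgery}, since $\prod_k(1+C/M_k)\le3/2$. In (c), the steps $j<k$ act separately on the two groups of bad cells. They enlarge the core, and change its distance to the other group, by at most $C\sum_{j<k}r_j\ll r_k$. Whatever remains of the first group is thus a $(2r_k,\ell_{k+1})$-island, and it is filled at step $k$.
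\end{proof}

Part (c) is the reason for working with admissible networks: this class is exactly invariant under the insertion and removal of isolated admissible patches.

\subsection{The Path Integral}
Let $Z(\zeta)$ be the part of the bosonic Feynman-Kac integral for $e^{-\tau n\hat H/\hbar}$ in which the final configuration is the initial one shifted by $\zeta$, and the displacements of the particles add up to zero. It vanishes unless $N\zeta=0$ in $\Lambda$.

A path determines a network by the following \emph{$\delta$-rule}. Two cells are joined by an $i$-bond if $|x_{c'}-x_c-e_i|_\infty\le\delta$ throughout their slab. The mark of a cell is $0$ if $\osc x_c\le\delta$, and $\lceil\osc x_c\rceil$ otherwise.

We describe fields by the variables
\[
\eta_c=\hbar^{-1/2}\dot x_c,\qquad \eta_b=\hbar^{-1/2}\int_0^1\xi_b\,dt,\qquad
\|\eta\|^2=\sum_c\|\eta_c\|_{L^2}^2+\sum_b|\eta_b|^2 .
\]
When $x$ changes by $\sqrt\hbar\,u$, we denote the change of $\eta$ by $\nabla u$. A function of the field in a chart is extended to arbitrary $\eta$ by orthogonal projection onto the gradients in that chart. The form
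\[
Q_*(\eta)=\sum_c\|\eta_c\|^2_{L^2}+\frac{2c_0}{\hbar}\sum_b\int_0^1|\xi_b|^2dt
\]
is comparable to $\|\eta\|^2$. All Gaussian integrals below are Wiener integrals, normalized by their common kinetic term. Norms and shifts refer to the Cameron-Martin space.

Let $h_c=h(X-x_c)-\frac{c_0}2\sum_{b\ni c}|\xi_b|^2\ge0$. For a good cell we compute $h_c$ in its chart. Let $-\phi_0(c)\ge0$ be the quadratic Taylor polynomial of $\hbar^{-1}\int_0^1h_c\,dt$, and put
\[
S_0=\tfrac12Q_*-\sum_{c\text{ good}}\phi_0(c),\qquad
K_0(c)=\chi_c\exp\Big(-\hbar^{-1}\int_0^1h_c\,dt-\phi_0(c)\Big)-1 .
\]
Here $\chi_c$ is the indicator that all bonds and oscillations in the chart of radius $\ell_0$ are at most $\delta$. Let $f_0^2$ be the sum of $|\eta_b|^2$ and $\hbar^{-1}(\osc x_{c'})^2$ over this chart. If $\chi_c=1$, the exponent above is bounded by $C\min\{\delta,\sqrt\hbar f_0\}f_0^2$. If $\chi_c=0$, then $f_0\ge c\delta/\sqrt\hbar$. Since $\delta\ll\kappa_0$, we get
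\begin{equation}\label{eq:K0}
|K_0|\le C_{k_0,\delta}\sqrt\hbar\,e^{\kappa_0f_0^2}\le\eps_0e^{\kappa_0f_0^2}.
\end{equation}

For a defect $\gamma$ we define a function $F_\gamma$ of the field on $\hat\gamma$. It vanishes unless this field extends to a $2\delta$-placement of $\gamma$ and the marks and bonds within $\hat\gamma$ obey the $\delta$-rule. Otherwise
\[
F_\gamma=\exp\Big(-\frac1\hbar\int_0^{\tau n}\Big[\sum_{c\in\gamma\text{ bad}}h_c+\int_{V_\gamma}g(X-y)\,dy\Big]dt\Big),
\]
evaluated in the extension, where $V_\gamma$ is the complement of the tiles at the given time. The boundary of $V_\gamma$, and all particles near it, are determined by $\hat\gamma$. Hence the choice of extension is irrelevant. Put $F_G=\prod_\gamma F_\gamma$.

\begin{proposition}\label{prop:rep}
With the sum taken over admissible toric networks of total displacement zero,
\begin{equation}\label{eq:rep}
e^{\tau n(\mu N-P|\Lambda|)/\hbar}Z(\zeta)=\sum_G\frac1{|{\rm Aut}\,G|}\int e^{-S_0}F_G\prod_{c\text{ good}}(1+K_0(c)).
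\end{equation}
Moreover, for some $c_1>0$ independent of $\hbar$,
\begin{equation}\label{eq:hole}
F_G\le\exp\Big(-\frac{c_1}{\hbar}\beta(G)+\frac{\kappa_0}{\hbar}\sum_{c\text{ bad}}(\osc x_c)^2\Big).
\end{equation}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:adm}(a), a physical path with its network satisfies all the constraints on the right of \eqref{eq:rep}. Conversely, take a field that satisfies them, and fix a time. We show that the tiles and the sets $V_\gamma$, which we call pieces, partition $\Lambda$.

Their oriented boundaries cancel, so the sum of their indicator functions is almost everywhere a constant. By Stokes' theorem, the sum of their signed volumes does not change when a defect is filled, whatever positions are given to the new cells. For the final toric defect this sum is the same as in its placement, namely $|\Lambda|$. So the constant is one.

Now let $y\in\Lambda$. If $y$ is in the tile of a cell with $\varrho\ge2\ell_0$, the ball of radius $\ell_0/4$ around $y$ is covered by tiles of its chart. Otherwise $y$ is in some $V_\gamma$, or in the tile of a cell of $\hat\gamma$ with $\varrho<2\ell_0$. The placement of $\gamma$ then shows that the ball is covered by $V_\gamma$ and by tiles of cells of $\hat\gamma$ with $\varrho<5\ell_0$. In both cases no other piece can overlap the ball. But every particle has a piece of its own within distance $2$: its tile if it is good, and $V_{\gamma'}$ if it is a bad cell of $\gamma'$. Near $y$, the configuration therefore agrees with that of a single chart or with the placement of a single defect. It follows that the hard core is respected, that the $\delta$-rule returns $G$, and that the weight is the one given by \eqref{eq:stab}. This proves \eqref{eq:rep}.

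For \eqref{eq:hole} we may argue within one defect. A marked cell has $\osc x_c\ge\delta m(c)/2$. Let $c$ lack its bond in direction $e$, and suppose that $\osc x_c<\delta/4$. Any particle that comes within $\delta/2$ of $x_c+e$ is then bad and has oscillation at least $\delta/4$. At a given time one particle can do this for at most $2d$ missing bonds. If no particle does so during half of the slab, then $\int h_c\ge c\delta^2$ by \eqref{eq:coerc}. By (P3) we conclude that
$\int\sum_{\rm bad}h_c+\kappa_0\sum_{\rm bad}(\osc x_c)^2\ge c\kappa_0\delta^2\beta(G)$.
\end{proof}

\section{General Spectral Asymptotics}\label{sec:gen}
\subsection{Preliminaries}
We identify a $d\times d$ matrix $T$ with the element $\eta_b=Te_i$ (on $i$-bonds), $\eta_c=0$. Starting from $T_{-1}=T_0=0$, we will construct for $j\ge1$ matrices $T_j$, and seminorms $f_j$ and polynomials $\phi_j$ on a chart of radius $\ell_j$, with the following property.
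\begin{itemize}
\item[(H1)] $f_j^2$ is a quadratic form of trace at most $C$. The polynomial $\phi_j$ has degree at most two in $\eta-T_{j-1}$, and its part $\phi_j^{(i)}$ of degree $i$ is bounded by $C\eps_{j-1}f_j(\eta-T_{j-1})^i$. It is invariant under spatial inversion and time reversal.
\end{itemize}
Assume this for $j\le k$. On any network put
\[
S_k=\tfrac12Q_*-\sum_{j=0}^k\ \sum_{c:\varrho(c)\ge\ell_j}\phi_j(c),
\]
and let $Q_k$ be the Hessian of $S_k$, with $Q_{-1}=Q_*$. For $j\ge1$ we have $|Q_j-Q_{j-1}|\le C\eps_{j-1}\ell_j^D\|\eta\|^2$. Hence $c\|\eta\|^2\le Q_k\le C\|\eta\|^2$ uniformly.

On $\Z^D$, the gradient of $S_k$ at a matrix $T$ is translation invariant, and its cell components vanish by inversion symmetry. By coercivity it vanishes for exactly one matrix, which is our definition of $T_k$. A linear functional of norm $\eps$ on $B_\ell$, summed over translations, has coefficients at most $C\eps\ell^{D/2}$. Therefore
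\begin{equation}\label{eq:T}
|T_j-T_{j-1}|\le C\eps_{j-1}\ell_j^{D/2},\qquad f_j(T_k-T_{j-1})\le1\quad(j\le k).
\end{equation}

On a toric network with a placement, expand $S_k$ around $T_k$. The contribution of level $j$ differs from the flat one only on the cells with $\varrho<3\ell_j$. By \eqref{eq:vol} there are at most $C\ell_j^D\beta(G)$ of them. Summing over $j$ gives
\begin{equation}\label{eq:S}
S_k=s_k|G|+\tfrac12Q_k(\eta-T_k)+\lambda_G(\eta-T_k)+O(\beta(G)),\qquad\|\lambda_G\|^2\le C\beta(G).
\end{equation}
Here $|G|$ is the number of cells, $s_k$ is independent of $G$, the error is independent of $\eta$, and the linear functional $\lambda_G$ is supported within $20\ell_k$ links of the bad cells.

The next two lemmas are proved in the Appendix.

\begin{lemma}[Regularity]\label{lem:reg}
Let $Q$ be a convex combination of $Q_{k-1}$ and $Q_k$ on $\Z^D$, and let $L\ge\ell_{k+1}/2$. Let $\bar u$ minimize $Q(\nabla\,\cdot)$ among the functions equal to $u$ outside $B_L$, and put $f(\nabla u)=\|\nabla\bar u\|_{B_{L/4}}$. Then $f$ depends only on $\nabla u$ in $B_{2L}$, the trace of $f^2$ is at most $C$, and
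\[
\|\nabla\bar u\|_{B_r}\le C(r/L)^{D/2}f(\nabla u),\qquad 1\le r\le L/8 .
\]
\end{lemma}

Let $\cZ_k(G)=\int e^{-Q_k(\nabla u)/2}\,du$, with $u$ fixed at one point of each connected component. For $\zeta\in\cL'$, written in lattice coordinates, let $\T_\zeta$ be the quotient of $\Z^D$ by $n\Z^d$ and $(\zeta,\tau n)$.

\begin{lemma}[Determinants]\label{lem:det}
If $G$ is toric, has a placement, and $n\ge\ell_{k+1}$, then
\[
\cZ_k(G)\le e^{C\Sigma(G)}\cZ_k(\T_0),\qquad \Sigma(G)=\sum_{r=1,2,4,\dots\le n}\max\{N_r,1\}.
\]
\end{lemma}

\subsection{Renormalization}
Expand the product in \eqref{eq:rep}. A \emph{term of level $0$} is an admissible network with a set of good cells, each carrying the \emph{atom} $K_0$. In general a term of level $k$ will be an admissible network with atoms of levels $j\le k$. An atom of level $j$ is a function of $\eta$ in a chart of radius $\ell_j$. The value of the term is
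\begin{equation}\label{eq:term}
\int e^{-S_k}F_G\prod\text{atoms},
\end{equation}
divided by the number of its automorphisms. Let $X_j$ consist of the bad cells and the centers of the atoms of level at most $j$. We pass from level $k$ to level $k+1$ in two moves.

\paragraph{Islands.} Fill every $k$-island of $X_k$ and remove its atoms. At its center, which we choose uniformly among the possible ones, put an \emph{island atom} of level $k+1$. It is labelled by what has been removed, and it equals the probability of this center times
\begin{equation}\label{eq:ratio}
\frac{\int_{\rm patch}e^{-S_k}F_{\rm patch}\prod\text{atoms}}{\int_{\rm flat}e^{-S_k}} .
\end{equation}
Both integrals run over the field in $B_{\ell_{k+1}/2}$, with the field outside held fixed. By Lemma~\ref{lem:adm}(c) the factor $F_G$ splits accordingly, so \eqref{eq:term} is unchanged. The labels make the move invertible. The symmetry factors agree because a patch has no nontrivial automorphism that fixes its exterior.

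\paragraph{Counterterms.} Write $e^{-S_k}=e^{-S_{k+1}}\prod_c\big(1+(e^{-\phi_{k+1}(c)}-1)\big)$ and expand. The factors $e^{-\phi_{k+1}}-1$ are the \emph{counter atoms} of level $k+1$.

\medskip
The outcomes are the terms of level $k+1$, and their sum is again \eqref{eq:rep}. Terms on patches are defined by the same moves. Two properties follow by induction. First, in a term of level $k$,
\begin{equation}\label{eq:survive}
X_j\text{ has no $j$-island for any }j<k .
\end{equation}
Second, the possible contents of a $k$-island do not depend on its surroundings. Indeed, undoing the earlier moves acts separately on the island and on the rest, and enlarges the core by at most $Cr_{k-1}$; one then applies Lemma~\ref{lem:adm}(c). The list of possible atoms of each level is therefore independent of $n$, $\tau$ and $\zeta$, and it is invariant under translations and both reflections.

For an atom $K$ of level $j$ put $\|K\|_j=\sup|K|\exp(-\kappa_jf_j(\eta-T_{j-1})^2)$. Its \emph{size} is $\|K\|_j$, except that a counter atom is given the size $\eps_{j-1}/\kappa_j$. Let $K_j$ be the sum of all possible atoms of level $j$ at one cell. Our second induction hypothesis is
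\begin{itemize}
\item[(H2)] $\|K_j\|_j\le\eps_j$, and the sizes of the possible atoms at one cell add up to at most $M_j^{D+2}\eps_j$.
\end{itemize}
For $j=0$ this is \eqref{eq:K0}. In the next two lemmas we assume (H1) and (H2) up to level $k$.

Divide space-time into nested boxes with sides comparable to $\ell_j$, which we call $j$-boxes. Given a term and a placement of its network, let $m_\Delta$ be the number of counter atoms of level $j$ whose centers start in the $j$-box $\Delta$. The \emph{weight} of the term is
\[
w=\alpha^{\beta(G)}\prod_{\rm atoms}(C\cdot\text{size})\prod_\Delta m_\Delta! .
\]

\begin{lemma}\label{lem:gauss}
Let the field range over all fields modulo translations of the components, or over those with prescribed values outside a box. Let $\cZ$ be the corresponding integral of $e^{-Q_k(\nabla u)/2}$. For every linear functional $\lambda$,
\[
\int e^{-S_k+\lambda(\eta-T_k)}F_G\prod|\text{atoms}|
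\le w\,\cZ\,\exp\big(-s_k|G|+C\|\lambda\|^2-c\min\|\eta-T_k\|^2\big).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:T} we may evaluate all seminorms at $\eta-T_k$, at the price of changing constants. Consider $m$ counter atoms in one $j$-box, and let $f$ be the maximum of their seminorms. Since $m\eps_{j-1}\le C\ell_j^D\eps_{j-1}\ll\kappa_j$, their product is at most
\[
\big(C\eps_{j-1}(1+f^2)\big)^me^{Cm\eps_{j-1}f^2}\le(C\eps_{j-1}/\kappa_j)^m\,m!\,e^{\kappa_jf^2}.
\]
The supports of these groups, and of the other atoms of a given level, have bounded overlap. With \eqref{eq:hole} and \eqref{eq:S}, the integrand is therefore at most
\[
w\exp\big(-s_k|G|-\tfrac12Q_k+\lambda-\lambda_G+\cF^2\big),
\]
where $\cF$ is a seminorm with $\cF^2\le C\sum_j\kappa_j\|\cdot\|^2\le Q_k/100$. Under the centered Gaussian measure, $\nabla u$ has covariance at most $C$. The trace bounds, and comparison with Brownian motion for the oscillations, give $\E\cF^2\le C(\beta(G)+\#\text{atoms})$.

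Shift the field by the minimizer of $Q_k(\eta-T_k)$ and apply the Cauchy-Schwarz inequality. The claim then follows from the bound
$\E e^{tF^2/2}\le\exp\big(\frac{t}{2(1-t)}\E F^2\big)$,
which holds for $0<t<1$ and every $F$ that is $1$-Lipschitz in the Cameron-Martin norm \cite{AMS}. Factors $e^{C\beta(G)}$ are absorbed because $e^{-c_1/\hbar}\ll\alpha$.
\end{proof}

A term is \emph{pointed} if a cell of slab $0$ is distinguished. For each pointed network we fix a placement in which this cell starts at the origin. Let $m_j$ be the number of atoms of level $j$, with $\beta(G)$ added to $m_0$. Put $w_j=(\alpha/\ell_j)^{0.9}$.

\begin{lemma}[Counting]\label{lem:count}
Fix a constant $C_1$, let $\hbar$ be small, and let $\ell_{k+1}\le n<\ell_{k+2}$. Consider the pointed terms with given $m_0,\dots,m_k$ that have a placement and satisfy \eqref{eq:survive}. The sum of $we^{C_1\Sigma}$ over those with a bad cell is at most $\prod_jw_j^{m_j}$. So is the sum of $w$ over those on a given network without bad cells.

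If these bounds are summed over all $(m_j)$, except for the empty term and a single atom of level $k$, the result is at most $(\alpha/\ell_k)^{1.4}$.
\end{lemma}
\begin{proof}
Let $Y_j$ be the set associated with $X_j$ in Lemma~\ref{lem:partner}, and let $n_j$ be the largest number of its points at mutual distances above $100\ell_j$. For $j<k$, the lemma supplies a partner for each point in a $100\ell_{j+1}$-separated subset of $Y_j$. Hence $n_{j+1}\le n_j/2+m_{j+1}$ and $n_0\le m_0$, so that
\[
n_j\le\nu_j:=\sum_{i\le j}2^{i-j}m_i,\qquad
\Pi:=\prod_jM_j^{C\nu_j}\le\prod_jM_j^{C'm_j}.
\]
We let the constant in $\Pi$ change from line to line. At most $C\nu_j$ of the $j$-boxes meet $Y_j$. For $j<k$ they lie among the $CM_j^D\nu_{j+1}$ subboxes of the boxes that meet $Y_{j+1}$, so they can be chosen in at most $M_j^{C\nu_j}e^{C\nu_{j+1}}$ ways. There are at most $M_k^C$ boxes of level $k$. Thus there are at most $\Pi$ possible families of occupied boxes. If there is a bad cell, then all $\nu_j\ge1$, and both $n^C$ and $e^{C_1\Sigma}$ are at most $\Pi$.

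We claim that at most $\Pi$ pointed networks with a bad cell can occur. Call the origin and the starting points of the bad cells \emph{special}. Record all cells that start within distance $30$ of a special point, with their starting points and displacements to precision $1/100$, their marks, and the links among them. Given the occupied boxes, there are $C^{m_0}$ possible records.

Compare two placements with the same record. Beyond distance $10$ from the recorded special points they tile the same region, by (P2). Between distances $10$ and $25$ their phases differ by less than $1/20$. The difference of the phases thus extends to a continuous map on space-time, which is small near the special points and has bounded oscillation on unit boxes. Let $\varphi$ be its lift to $\R^d$ that is small at the origin. It has $n^C$ possible periods, and near each special point it is close to an integer vector. Keep one placement fixed. Specifying $\varphi$ to precision $\ell_j$ in each occupied $j$-box, for $j=k,\dots,0$, shows that these integer data have at most $\Pi$ values.

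Suppose that two placements have the same record and the same integer data. Their phases are then $\theta$ and $\theta+\varphi$, where $\varphi$ is single-valued and small near the special points. For $0\le t\le1$ the map $\theta+t\varphi$ satisfies the bounds in (P2). Its zeros at integer times therefore move continuously in $t$, keep their neighbors and successors, and move by less than $1/10$ in the recorded zone. This extends the identification of the recorded cells to an isomorphism of pointed networks, and it deforms one field into the other. The claim follows.

Now fix the network. There are at most $\Pi$ choices for the occupied boxes and for the numbers of atoms of each kind in them. In a $j$-box, $m$ counter atoms can be placed in at most $(C\ell_j^D)^m/m!$ ways, which cancels the factorial in $w$. By (H2) the total is at most $\prod_j(M_j^C\alpha/\ell_j)^{m_j}\le\prod_jw_j^{m_j}$.

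For the last statement, note that bad cells never occur singly. The terms in question therefore have $m_k\ge2$ or, by Lemma~\ref{lem:partner}, $\nu_{k-1}\ge2$. Since $w_{j+1}\ge w_j^{1.1}$, both cases give $\prod_jw_j^{m_j}\le w_k^{1.8}$. The sum is thus at most $2w_k^{1.62}\prod_j(1-w_j^{0.1})^{-1}\le(\alpha/\ell_k)^{1.4}$.
\end{proof}

\begin{proposition}\label{prop:step}
If (H1) and (H2) hold up to level $k$, then $f_{k+1}$ and $\phi_{k+1}$ can be chosen so that they hold at level $k+1$.
\end{proposition}
\begin{proof}
On $\Z^D$ write $\eta-T_k=\nabla u$. Let $\bar u$ and $f_{k+1}=f$ be given by Lemma~\ref{lem:reg} with $Q=Q_k$ and $L=\ell_{k+1}/2$. We may assume that $\bar u$ vanishes at the center. Let $v=\chi\bar u$, where $\chi$ is a symmetric cutoff that equals one on $B_{2r_k}$ and zero outside $B_{3r_k}$. By the lemma,
\begin{equation}\label{eq:v}
\|\nabla v\|\le CM_k^{-D/2}f_{k+1}.
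\end{equation}
Also, $\nabla\bar u$ is $Q_k$-orthogonal to the gradient of every function supported in $B_L$.

\paragraph{A single atom of level $k$.} These islands add up to $\bar K=\E K(\nabla u'+\nabla v)$. Here $K$ is an average of translates of $K_k$ within the core, and $u'$ is the centered Gaussian field with zero values outside $B_L$. By the Cameron-Martin formula,
\[
\bar K=\E\Big[K(\nabla u')\exp\big(Q_k(\nabla u',\nabla v)-\tfrac12Q_k(\nabla v)\big)\Big],\qquad \E K(\nabla u')^2\le C\eps_k^2 .
\]
Let $\phi_{k+1}$ be the Taylor polynomial of degree two in $v$. It satisfies (H1), and the remainder is at most $C\eps_k\|\nabla v\|^3e^{C\|\nabla v\|^2}$. Since $D\ge3$ and $k_0$ is large,
\[
\|\bar K-\phi_{k+1}\|_{k+1}\le C\eps_kM_k^{-3D/2}\kappa_{k+1}^{-3/2}\le CM_k^{-1/5}\eps_{k+1}\le\eps_{k+1}/3 .
\]
Islands that consist of one atom of level $k$ at the same cell impose the same condition on their surroundings. We combine them into a single island atom. The sizes of these combined atoms add up to at most $C\eps_k$.

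\paragraph{Other islands.} Close the patch and its filling into toric networks $G$ and $\T_0$, with $n=10\ell_{k+1}$ and $\tau=1$. By Lemmas~\ref{lem:surgery} and \ref{lem:adm}, $G$ has a placement. The function $\bar u-v$ vanishes on $B_{2r_k}$, so it is also defined on $G$. In \eqref{eq:ratio} we shift the field by $\bar u-v$ in the numerator and by $\bar u$ in the denominator. Both integrals then have zero boundary values, and the atoms, $F_{\rm patch}$ and $\lambda_G$ are unchanged. The constant terms produce the factor $e^{-Q_k(\nabla v)/2}\le1$.

In the numerator there is also a cross term. It involves the shifted field $u'$ only outside $B_{3r_k/2}$. By the Poincar\'e inequality on the adjacent shell, this part of $u'$ extends to a function $u''$ on $\Z^D$ with comparable energy. The cross term equals $Q_k(\nabla u'',\nabla\bar u-\nabla v)=-Q_k(\nabla u'',\nabla v)$, so it has norm at most $C\|\nabla v\|$. By Lemma~\ref{lem:gauss}, the modulus of \eqref{eq:ratio} is at most $w\,\mathcal R\,e^{C\|\nabla v\|^2}$, where $\mathcal R$ is the ratio of the two centered Gaussian integrals with zero boundary values.

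Without bad cells we have $\mathcal R=1$. In general, use $\bar u-v$ as a trial function on $G$, and integrate over the field outside $B_L$ with the Gaussian measure of $\T_0$. This gives
\[
\cZ_k(G)/\cZ_k(\T_0)\ge\mathcal R\,\E e^{-Q_k(\nabla v)/2}\ge c\mathcal R,
\]
and so $\mathcal R\le e^{C\Sigma(G)}$ by Lemma~\ref{lem:det}. Each island, taken up to translation, yields $n^D$ different pointed terms. By \eqref{eq:v} and Lemma~\ref{lem:count}, the sizes of all these island atoms at one cell add up to at most $n^{-D}(\alpha/\ell_k)^{1.4}\le\eps_{k+1}/3$.

Finally, $\|e^{-\phi_{k+1}}-1+\phi_{k+1}\|_{k+1}\le C\eps_k^2\kappa_{k+1}^{-2}\le\eps_{k+1}/3$. The three bounds give $\|K_{k+1}\|_{k+1}\le\eps_{k+1}$. The total size is at most $C\eps_k/\kappa_{k+1}\le M_{k+1}^{D+2}\eps_{k+1}$.
\end{proof}

For fixed $n$, the sums rearranged above converge absolutely: there are finitely many underlying graphs, and the factor $\alpha^{\beta(G)}$ controls the marks and lifts.

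\subsection{The Phonon Spectrum}
By \eqref{eq:T} the matrices $T_k$ have a limit $T_\infty$. We define
\[
\cL_\hbar=(1+\sqrt\hbar\,T_\infty)\cL,
\]
and from now on $\Lambda=\R^d/n\cL_\hbar$. The last ingredient is also proved in the Appendix.

\begin{lemma}\label{lem:casimir}
There are a real symmetric matrix $\mathsf D(\bk)$, whose entries are quadratic forms and which is positive definite for $\bk\ne0$, a number $\mathfrak m\in(\frac12,\frac32)$, and a sequence $e_n$ with the following property. Let $\omega_\sigma(\bk)^2$ be the eigenvalues of $\mathsf D(\bk)$. Then for each fixed $\tau$, uniformly in $\zeta\in\cL_\hbar$,
\[
\cZ_{k_*}(\T_\zeta)=\Big(\frac{N}{2\pi\tau n}\Big)^{d/2}e^{-\tau ne_n}
\Big(\mathfrak m\Tr e^{-\tau H_\ph-i\zeta\cdot P_\ph/n}+o(1)\Big).
\]
\end{lemma}

\begin{theorem}[Phonon spectrum]\label{thm:main}
Let $d\in\{2,3\}$, and let $W$ satisfy Assumptions~\ref{ass:core} and \ref{ass:stab}. There is $\hbar_0>0$ such that the following holds for each fixed $\hbar\in(0,\hbar_0)$, with $\cL_\hbar$ and $\omega_\sigma$ as above, for $N=n^d$ bosons on $\R^d/n\cL_\hbar$ as $n\to\infty$.
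\begin{itemize}
\item[(a)] For every $j\ge1$ and $\bq\in\cL_\hbar^*$, formula \eqref{eq:main} holds uniformly in $\bg\in\cL^*_\hbar$.
\item[(b)] If $n\dist(\bp_n,\cL_\hbar^*)\to\infty$, then $n\big(E_1(\bp_n)-E_0-\hbar^2|\bp_n|^2/(2N)\big)\to\infty$.
\end{itemize}
\end{theorem}
\begin{proof}
We first separate the center of mass. Put $t=\tau n$. The trace of $e^{-t\hat H/\hbar}$ times the translation by $y$ is a sum over the mean displacement $v$ of the paths. Subtracting the uniform motion with velocity $v/t$ shows that the contribution of $v$ is $e^{-N|v|^2/(2\hbar t)}Z(y-v)$. We take the Fourier coefficient in $y$ and integrate over $v$. With $E_j'(\bp)=E_j(\bp)-\hbar^2|\bp|^2/(2N)$, the result is
\begin{equation}\label{eq:fourier}
\sum_je^{-tE_j'(\bp)/\hbar}=\Big(\frac{2\pi\hbar t}{N}\Big)^{d/2}\frac1{|\Lambda|}\sum_{\zeta:N\zeta=0}e^{i\zeta\cdot\bp}Z(\zeta).
\end{equation}
The sum on the right has $N^d\le n^9$ terms.

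Next we write $Z(\zeta)$ as a sum of terms of level $k=k_*$. A sum over terms is $1/N$ times the sum over pointed terms. We measure all contributions in the unit
\[
U=\frac{|\Lambda|}{N}\hbar^{-d/2}\,e^{-t(\mu N-P|\Lambda|)/\hbar-tNs_k}\,\cZ_k(\T_0).
\]

\paragraph{Networks with a bad cell.} If such a network is disconnected, then each component has a bad cell in every slab, since otherwise its tiles would cover $\Lambda$. The translations of the additional components thus contribute a factor at most $e^{\beta(G)}$ for large $n$. We apply Lemmas~\ref{lem:det}, \ref{lem:gauss} and \ref{lem:count}. Since $\Sigma\ge\log n$, increasing $C_1$ by $10$ shows that these networks contribute at most $n^{-10}U$ for each $\zeta$.

\paragraph{Sheared networks.} A network without bad cells is a quotient of $\Z^D$, and there are at most $n^C$ of them. The periods of $\Lambda$ correspond to vectors $z_1,\dots,z_d\in\Z^d$. If $z_i\ne ne_i$ for some $i$, the mean bond vectors differ by at least $c/n$ from those of $\cL_\hbar$. By \eqref{eq:T} we have $|G|\,|T_\infty-T_k|^2\to0$, and so $\min\|\eta-T_k\|^2\ge cn^{D-2}$. By the same three lemmas, the total contribution is at most $n^Ce^{-cn}U$.

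\paragraph{The remaining networks.} Since the total displacement is zero, these occur only for the $N$ twists $\zeta\in\cL_\hbar/n\cL_\hbar$, and then $G=\T_\zeta$. The term without atoms equals $(1+o(1))\,U\cZ_k(\T_\zeta)/\cZ_k(\T_0)$. By Lemmas~\ref{lem:gauss} and \ref{lem:count}, the terms with atoms are together smaller by a factor $O(w_k)=o(1)$.

\medskip
We insert these estimates and Lemma~\ref{lem:casimir} into \eqref{eq:fourier}. There are then numbers $\mathcal E_n$, independent of $\tau$ and $\bp$, such that for each $\tau=1,2,\dots$, uniformly in $\bp$,
\begin{equation}\label{eq:trace}
\sum_je^{-\tau n(E_j'(\bp)-\mathcal E_n)/\hbar}
=\mathfrak m\sum_{\bq:\ \bp-\bq/n\in\cL_\hbar^*}\ \sum_je^{-\tau\lambda_j(\bq)}+o(1).
\end{equation}

Let $\bp=\bg_n+\bq/n$, with an arbitrary sequence $\bg_n\in\cL^*_\hbar$. Since $\Tr e^{-\tau H_\ph}<\infty$, only the given $\bq$ contributes in the limit. Put $y_j=e^{-n(E'_j(\bp)-\mathcal E_n)/\hbar}$. By \eqref{eq:trace}, the measures $\sum_jy_j\delta_{y_j}$ have uniformly bounded supports and all their moments converge. They therefore converge weakly to $\mathfrak m\sum_je^{-\lambda_j(\bq)}\delta_{e^{-\lambda_j(\bq)}}$. For $\bq=0$ the eigenvalue $\lambda_1=0$ is simple and isolated, so $\mathfrak m$ is a limit of integers. Hence $\mathfrak m=1$, and $n(E_j'(\bp)-\mathcal E_n)/\hbar\to\lambda_j(\bq)$ for every $j$.

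Averaging a nonnegative ground state over translations shows that $E_0=E_1(0)$. Thus $n(E_0-\mathcal E_n)\to0$, which proves (a). In case (b) the right side of \eqref{eq:trace} tends to zero, which proves (b).
\end{proof}

\begin{remark}
The forms $Q_k$ tend to $Q_0$ as $\hbar\to0$, uniformly in $k$. If $W$ is $C^2$ near $\cL\setminus\{0\}$, the construction in the Appendix therefore shows that $\mathsf D(\bk)$ tends to the classical acoustic matrix $\frac12\sum_{z\in\cL\setminus\{0\}}(\bk\cdot z)^2\,W''(z)$. At fixed $\hbar$ it includes the effects of anharmonicity and of all virtual defects.
\end{remark}

\section{Applications}\label{sec:app}
\subsection{Hard Disks with a Repulsive Shell}
Let $d=2$ and let $\cL$ be the triangular lattice of unit spacing. For $a=1-\eps$ and $\lambda>0$, put in polar coordinates
\[
W(r,\vartheta)=\frac{(1+\eps-r)_+^2}{2\eps}\,(1+\lambda\sin^23\vartheta)\quad(r\ge a),\qquad W=+\infty\quad(r<a).
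\]

\begin{theorem}
For small $\eps>0$ and every $\lambda>0$, the conclusions of Theorem~\ref{thm:main} hold for this nonnegative potential.
\end{theorem}
\begin{proof}
Assumption~\ref{ass:core} is clear. Let $A(X)$ be the area of the part of the Voronoi cell of $0$ within distance $a$ of $0$. Then \eqref{eq:stab} holds with $P=\sqrt3$, $\mu=\frac32(1+\eps)$, $R=2.2$ and
\[
h=\tfrac12\sum_{x\ne0}W(x)+PA(X)-\mu,\qquad g=P\,\mathbf 1\{\dist(0,X)\ge a\}.
\]
If all distances are at least one, the part of a Voronoi cell within distance $1/\sqrt3$ has area at least $\sqrt3/2$, with equality only for the regular hexagon \cite{FT}. By compactness, $h\ge c>0$ for small $\eps$, unless $0$ has six neighbors close to the vertices of a regular unit hexagon. In that case let $1+y_i$ be their distances and $\pi/3+\psi_i$ the angles between them. Then
\[
A=\frac{\sqrt3}2+\frac1{2\sqrt3}\sum_iy_i+c\sum_i\psi_i^2+O(|y|^2+|y||\psi|+|\psi|^3).
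\]
The linear term combines with the radial part of $W$ to give at least $\frac14\sum_i\min\{y_i^2/\eps,|y_i|\}$. Hence $h\ge c(|y|^2+|\psi|^2)$ already for $\lambda=0$. If $y_1\le\eps/2$, the anisotropy adds at least $\frac{\lambda\eps}{16}\sin^23\vartheta_1$. This proves \eqref{eq:coerc}. The other requirements are immediate.
\end{proof}

\subsection{Hard Spheres with an Attractive Shell}
Let $d=3$, let $\cL$ be the face-centered cubic lattice with shortest distance one, and let $a=1-\eps$.

\begin{theorem}
Let $\eps$ be small. Let $W$ be even, infinite for $|x|<a$, of class $C^3$ for $|x|\ge a$, and zero for $|x|\ge1+\eps$. Suppose that its minimum $-J<0$ is attained exactly at the twelve shortest vectors of $\cL$, with positive definite Hessians. Then the conclusions of Theorem~\ref{thm:main} hold.
\end{theorem}
\begin{proof}
The covering radius of $\cL$ is $1/\sqrt2<a$. At most twelve non-overlapping unit spheres can touch a given one \cite{SW}. By compactness, a particle therefore interacts with at most twelve others when $\eps$ is small. Take $P=0$, $g=0$, $\mu=-6J$, $R=1.2$ and $h=\frac12\sum_{x\ne0}W(x)+6J$, with a basis of shortest vectors. If $h$ is small, all twelve minima are occupied, and \eqref{eq:coerc} follows from their non-degeneracy.
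\end{proof}

\appendix
\section{Appendix}
\subsection{Regularity}
\begin{proof}[Proof of Lemma~\ref{lem:reg}]
The form $Q$ has range at most $2\ell_k$. Testing the equation with $\bar u-u$ gives $\|\nabla\bar u\|_{B_L}\le C\|\nabla u\|_{B_{2L}}$.

Let $v$ solve the equation in a box, and put $E(r)=\|\nabla v\|^2_{B_r}$. Let $\chi$ be a cutoff across the middle of a layer of width $s\ge10\ell_k$. Testing with $\chi v$ gives $Q(\nabla(\chi v))=-Q(\nabla(\chi v),\nabla((1-\chi)v))$, and the right side involves only the layer. Thus
\[
E(r)\le C\big(E(r+s)-E(r)\big)+Cs^{-2}\|v\|^2_{L^2(B_{r+s})} .
\]
Equivalently, $E(r)\le\vartheta E(r+s)+s^{-2}\|v\|^2_{L^2(B_{r+s})}$ with $\vartheta<1$. We iterate $cL/\ell_k$ times, with widths $s_i=\max\{cL\vartheta^{i/4},10\ell_k\}$. Since $e^{-cL/\ell_k}\le L^{-100}$, this yields
\begin{equation}\label{eq:cacc}
E(r)\le CL^{-2}\|v\|^2_{L^2(B_{r+L/100})}+L^{-100}E(r+L/100).
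\end{equation}
Differences of $\bar u$ under unit translations are again solutions. We apply \eqref{eq:cacc} to the differences of order up to three. The discrete Sobolev inequality for Hilbert-valued functions then gives
\begin{equation}\label{eq:point}
\sup_{z\in B_{r/2}}\|\nabla\bar u\|_{z+B_1}\le CL^{-D/2}\|\nabla\bar u\|_{B_r},\qquad L/4\le r\le L .
\end{equation}
This proves the decay estimate.

For the trace, apply \eqref{eq:cacc} with $r=L/4$ to $v=\bar u-\bar u(0)$. By \eqref{eq:point}, each value of $v$ in $B_{L/3}$ is a functional of $\nabla u$ of norm at most $CL^{1-D/2}$. The first term in \eqref{eq:cacc} therefore has trace at most $C$. For the second, note that $Q$ differs from its kinetic part by an operator of trace norm at most $C$ per cell. In each cell, the equation expresses the time derivative of $\bar u$, up to its mean, through this operator. The means and the bond variables have bounded dimension per cell. Hence $E(L/3)$ has trace at most $CL^D$.
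\end{proof}

\subsection{Determinants}
\begin{proof}[Proof of Lemma~\ref{lem:det}]
We start with $Q_*$. In each physical coordinate it is the Dirichlet form of a process that performs Brownian motion along the trajectories and jumps across bonds. Let $p_s^G$ be its heat kernel. Its time coordinate is exactly a Brownian motion on the circle of length $\tau n$. The probability of being in a given chart of radius $\varrho$ is thus at most $\min\{1,C\varrho/\sqrt s+C\varrho/(\tau n)\}$.

Let $y$ be a point of a good cell, and let $\chi$ be a cutoff in its chart of radius $\varrho$. For the flat generator $\mathcal A$, the standard kernel bounds give $|[\mathcal A,\chi]p^{\Z^D}_s(y,\cdot)|\le C\varrho^{-2}\min\{\varrho^{-D},s^{-D/2}\}$. Duhamel's formula for $\chi p_s^G(y,\cdot)$, together with $p^{\Z^D}\le p^{\T_0}$, yields
\begin{equation}\label{eq:heat}
p^G_s(y,y)-p^{\T_0}_s(0,0)\le C\varrho^{-D}\min\Big\{\frac{\sqrt s}\varrho,\ \frac\varrho{\sqrt s}+\frac\varrho{\tau n}\Big\}.
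\end{equation}
For bad cells this holds with $\varrho$ replaced by $1$. Indeed, $p^G_s(y,y)$ is at most the heat kernel of the circle, and $p^{\T_0}_s(0,0)$ is at least $e^{-Cs}$ times that kernel. We use the convention $\varrho=1$ for bad cells in the rest of the proof.

Add a mass term $m^2\|u\|_{L^2}^2$ and remove the pinning. The ratio of the integrals for $G$ and $\T_0$ tends to one as $m\to\infty$. Differentiating in $m$ shows that its logarithm is
\[
\frac d2\int_0^\infty e^{-m^2s}\big(\Tr p_s^G-\Tr p_s^{\T_0}\big)\frac{ds}s .
\]
Take $m=n^{-10}$. The inverses of the nonzero eigenvalues add up to at most $C|G|^2\le m^{-2}$, so returning to the pinned integrals costs at most a factor $n^C$. By \eqref{eq:heat} and \eqref{eq:vol}, the logarithm of their ratio is at most
\[
C\log n+C\sum_c\varrho(c)^{-D}\Big(1+\frac{\varrho(c)\log n}{\tau n}\Big)
\le C\sum_{r\text{ dyadic}}\max\{N_r,1\}\Big(1+\frac{r\log n}{n}\Big).
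\]
The cells with the maximal value of $\varrho$ contribute $C(\tau+\log n)$ here. Since $N_r$ decreases in $r$, Chebyshev's sum inequality bounds the right side by $C\Sigma(G)$.

Next we interpolate linearly from $Q_{j-1}$ to $Q_j$. The logarithmic derivative of the integral is $\sum_c\E\phi_j^{(2)}(c)$. If $\varrho=\varrho(c)\ge\ell_{j+1}$, condition on the field outside the chart of radius $\varrho/2$. The fluctuation inside has the same law as on $\Z^D$, and Lemma~\ref{lem:reg} bounds the contribution of the harmonic part. With $\eps_{-1}=1$, we obtain
\begin{equation}\label{eq:local}
\E\phi_j^{(2)}(c)=b_j(\varrho)+O\big(\eps_{j-1}(\ell_{j+1}/\varrho)^D\big).
\end{equation}
The number $b_j(\varrho)$ depends on the interpolation parameter but not on the network, and the same formula holds on $\T_0$. If $\varrho<\ell_{j+1}$, the term itself is of the size of the error, whether or not it is present on $G$. Since $\sum_{j\ge1}\eps_{j-1}\ell_{j+1}^D\le1$, the total difference is at most $C_{k_0}\sum_c\varrho(c)^{-D}\le C_{k_0}\Sigma(G)$. The constant of this lemma may depend on $k_0$, as it enters only through $C_1$ in Lemma~\ref{lem:count}.
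\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:casimir}]
Fix $J$. By \eqref{eq:local} with $\varrho=n/10$,
\begin{equation}\label{eq:tail}
\log\frac{\cZ_{k_*}(\T_\zeta)}{\cZ_J(\T_\zeta)}=\tau n\,c_{n,J}+O\Big(\tau\sum_{j>J}\eps_{j-1}\ell_{j+1}^D\Big),
\end{equation}
with $c_{n,J}$ independent of $\tau$ and $\zeta$. It remains to treat the finite-range form $Q_J$.

Its Bloch fibers $Q_J(p)$, $p=(p',\nu)\in[-\pi,\pi]^D$, act on $1$-periodic $\mathbb C^d$-valued functions of time. They are analytic in $p$ and positive, except that $Q_J(0)$ vanishes on the constants. Near $p=0$ the Schur complement onto the constants is comparable to $|p|^2$. By reality and time reversal it equals
\[
\nu^2\mathsf M_J+\mathsf C_J(p')+O(|p|^3),
\]
with real symmetric matrices $\mathsf M_J$ and $\mathsf C_J(p')$, the latter quadratic in $p'$. Put $\mathsf D_J=\mathsf M_J^{-1/2}\mathsf C_J\mathsf M_J^{-1/2}$.

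Let $Q^\circ$ be the form of a harmonic lattice with unit mass whose dynamical matrix is smooth, even, positive away from $p'=0$, and equal to $\mathsf D_J$ near $0$. The fibers of $Q_J$ and $Q^\circ$ have the same kinetic part and differ by a form of trace class. Hence $\Psi(p)=\log\det(Q^\circ(p)^{-1}Q_J(p))$ is periodic and smooth away from $0$.

The leading parts of the two Schur complements have determinants with the constant ratio $\det\mathsf M_J$. Near $0$, the function $\Psi$ is thus smooth up to a remainder whose derivatives of order $l$ are $O(|p|^{1-l})$. Its Fourier coefficients are therefore $O(|z|^{-D-1})$. In the pinned integrals, the fiber $p=0$ contributes $\Psi(0)-\log\det\mathsf M_J$. Poisson summation now gives
\[
\cZ_J(\T_\zeta)=(\det\mathsf M_J)^{1/2}\,\cZ^\circ(\T_\zeta)\exp\Big(-\tfrac12\tau nN\hat\Psi(0)+O_J(\tau/n)\Big).
\]
The integral $\cZ^\circ$ is a trace for independent oscillators with frequencies $\Omega_\sigma(p')$:
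\[
\cZ^\circ(\T_\zeta)=\Big(\frac N{2\pi\tau n}\Big)^{d/2}\prod_{p'\ne0}\prod_{\sigma=1}^d
\frac{e^{-\tau n\Omega_\sigma(p')/2}}{1-e^{-\tau n\Omega_\sigma(p')-ip'\cdot\zeta}} .
\]
Here $p'=\bk/n$, with $\bk\in\cL_\hbar^*/n\cL^*_\hbar$ written in lattice coordinates. The numerators are absorbed into $e_n$. By dominated convergence, the product of the remaining factors differs by $o(1)$, uniformly in $\zeta$, from the twisted phonon trace for $\mathsf D_J$.

Schur complements are monotone in the form, and the forms $Q_J$ converge in norm. Hence $\mathsf M_J$ and $\mathsf D_J$ converge to positive limits $\mathsf M$ and $\mathsf D$. Since $\mathsf M_0=1$, the number $\mathfrak m=(\det\mathsf M)^{1/2}$ is close to one for small $\hbar$. Letting $J$ tend to infinity slowly with $n$ in \eqref{eq:tail} completes the proof.
\end{proof}

\end{document}
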